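# Approximating Mean Flow Time with Release Times on Parallel Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ jobs with release times on $m$ identical machines, where $m$ is part of the input and preemption and migration are allowed. We give a polynomial-time $O(\log\log n)$-approximation algorithm for the mean flow time. This improves exponentially on the logarithmic ratio proved by Leonardi and Raz in 1997. We also compute a $(1+\varepsilon)$-approximation in time $n^{O(\varepsilon^{-2}\log\log n)}$ for every $m$, and in polynomial time when $m\ge C\varepsilon^{-2}\log n$, for an absolute constant $C$. All algorithms are deterministic and use no extra speed or machines.

## 1 Introduction

Each of $n$ jobs has a release time $r_j$ and a processing time $p_j$. The jobs run on $m$ identical machines, and an interrupted job may resume on any machine. If job $j$ completes at time $C_j$, its flow time is $F_j=C_j-r_j$. The problem of minimizing the total flow time is written $P|r_j,\mathrm{pmtn}|\sum F_j$.

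Baptiste, Brucker, Chrobak, Dürr, Kravchenko and Sourd [4] solved the case of equal processing times by linear programming. The general problem is NP-hard for two machines [7] and strongly NP-hard when $m$ is part of the input (see [4] and the corrected proof in [5]). This leaves the question of how well it can be approximated. The objective $\sum C_j$ has an approximation scheme [1], but that guarantee does not survive the subtraction of $\sum r_j$.

Leonardi and Raz [10] proved that the shortest-remaining-time rule has ratio $O(\log\min\{n/m,\,p_{\max}/p_{\min}\})$. We know of no better published ratio in polynomial time. The approximability of flow time is the tenth open problem of Schuurman and Woeginger [14]. For fixed $m$, Bansal [3] gave a quasi-polynomial approximation scheme, and Armbruster, Rohwedder and Wiese [2] gave one that also covers weights and unrelated machines.

Our main result, Theorem 13, gives ratio $O(\log\log n)$ in polynomial time and ratio $1+\varepsilon$ in time $n^{O(\varepsilon^{-2}\log\log n)}$, both for arbitrary $m$. In particular, the problem is not APX-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$. The super-constant lower bounds of [8, 9] are often quoted without specifying the model. We understand them to concern schedules without migration, and under the same assumption they cannot hold with migration. We do not obtain a constant ratio in polynomial time for every $m$.

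The algorithm has two components. The first is a rounding theorem for fractional schedules. At every time, it increases the number of unfinished jobs by at most a factor $1+\varepsilon$ plus $O(\varepsilon^{-1}\log n)$. This suffices when many jobs are present. The second is a dynamic program for the periods with few jobs. It describes how machine time is shared only approximately, and it corrects the errors by delaying tiny fractions of jobs. The rounding theorem then removes these fractions at a much smaller additive loss.

| Case | Ratio | Time | Source |
|---|---|---|---|
| any $m$, $p_j=p$ | $1$ | polynomial | [4] |
| any $m$ | $O(\log n)$ | polynomial | [10] |
| fixed $m$ | $1+\varepsilon$ | quasi-polynomial | [3] |
| any $m$ | $O(\log\log n)$ | polynomial | Theorem 13 |
| any $m$ | $1+\varepsilon$ | $n^{O(\varepsilon^{-2}\log\log n)}$ | Theorem 13 |
| $m\ge\log n$ | $1+O(\sqrt{(\log n)/m})$ | polynomial | Theorem 7 |

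*Table 1: Results for $P|r_j,\mathrm{pmtn}|\sum F_j$. Factors polynomial in the input length are omitted.*

## 2 Structural Properties

**Basic definitions.** We number the jobs in order of release and assume $m<n$. We also assume that $n$ exceeds a suitable constant. Smaller instances are solved exactly, with one linear program for each ordering of the release and completion times. Put
$$L=\lceil20\ln n\rceil,\qquad \eta=n^{-3},\qquad x^+=\max\{x,0\}.$$

For integer data, *slot* $t$ is the interval $[t,t+1)$. The *rate* of a job in a slot is the amount of processing it receives there. The *load* of a slot is the sum of these rates. A schedule is *busy* if no machine is idle while a job waits. Like the integrality argument in [4], our first lemma uses a flow network.

**Lemma 1.** *Let all $r_j$, $p_j$ and deadlines $D_j$ be integers. Suppose each job has rates in $[0,1]$ on $[r_j,D_j)$ with sum at most $p_j$. Suppose also that all loads are at most $m$ and that less than one unit of work is missing in total. Then some busy schedule with integer preemption times meets all deadlines.*

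*Proof:* Join a source to each job with capacity $p_j$. Join each job to its permitted slots with capacity $1$, and each slot to a sink with capacity $m$. The maximum flow exceeds $\sum p_j-1$, so there is an integral flow of value $\sum p_j$ [13]. As long as a job waits in a slot with an idle machine, move the last unit of that job to this slot. ∎

**Scaling.** We make the data polynomially bounded in the usual way (compare [6]). Take $p_{\max}/n^3$ as the time unit and round all $r_j$ and $p_j$ up to integers. To adapt an optimal schedule, delay it by one unit and insert one unit of time at each completion. Then round the completion times up. Each grows by at most $n+2$, while the optimum is at least $n^3$. Hence scaling loses a factor $1+O(1/n)$.

A busy schedule never has more unfinished work than a busy single machine. We can therefore treat each busy period of the single machine as a separate instance, keeping $n$ as an upper bound on the number of jobs. From now on all data and deadlines are integers, and all schedules lie in $[0,T)$, where
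$$T=\sum_jp_j\le n^4 .$$
Let $\mathrm{OPT}$ be the minimum of $\sum_j(D_j-r_j)$ over feasible integer deadlines. Then $\mathrm{OPT}\ge T$, and the construction in Lemma 1 takes polynomial time.

**Fractional schedules.** A *piece* of job $j$ has a *width* $\mu>0$, a deadline $D$, and rates $z(t)\in[0,\mu]$ on $[r_j,D)$ with sum $\mu p_j$. It is *alive* in these slots. Its *remaining length* at time $t$ is $p_j-\sum_{s<t}z(s)/\mu$.

In a *fractional schedule*, each job has finitely many pieces of total width $1$, and all loads are at most $m$. Let $A(t)$ be the total width alive in slot $t$. The *cost* of the schedule is $\sum_tA(t)$. The schedule is *plain* if every job has one piece, and then its cost is $\sum_j(D_j-r_j)$.

A schedule has *defect* $\xi$ if it is a schedule for the processing times $p_j-\xi$. We can always increase the defect by scaling rates down. All defects below are multiples of $\eta$ and at most $2L\eta$. Lemma 1 removes them at the end.

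**The invariant.** Fix a fractional schedule of some jobs within an interval $I=[a,b)$. Through Theorem 4, $p_j$ denotes the processing time after subtracting the defect. The *rank* $\rho_j$ is the total width of the pieces of jobs $i<j$ whose remaining length at time $r_j$ exceeds $p_j$.

Let $\beta\ge1/n$. Let $w$ be a nondecreasing function on $[0,\infty)$ with $w(0)=1$ that satisfies:

- **(w1)** $w(\kappa+1)\ge(1+\beta)\,w(\kappa)$ for all $\kappa\ge0$;
- **(w2)** $w(\rho_j+\theta)\ge(1+\beta\theta)\,w(\rho_j)$ for all jobs $j$ and all $\theta\in[0,1]$.

Define
$$\tau(k,\kappa)=\frac T\beta\cdot\frac{w(\kappa)-1}{(1+\beta)^k}.$$

We build a plain schedule from left to right. Let $x_1\ge\dots\ge x_\nu$ be the remaining times of the jobs released so far. To describe the fractional schedule at the same moment, place the pieces of these jobs side by side on $[0,\infty)$, in order of decreasing remaining length. Each piece occupies an interval as long as its width. Let $y(\kappa)$ be the remaining length at position $\kappa$, with $y=0$ after the last piece. We maintain
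$$\sum_{i=k+1}^{k+\ell}x_i\;\le\;\int_\kappa^{\kappa+\ell}y\;+\;\tau(k,\kappa)\tag{1}$$
for all integers $k,\ell\ge0$ with $k+\ell\le\nu$ and all real $\kappa\ge0$. This is weak majorization [12] between the tails of $x$ and $y$, with an error term resembling a Chernoff bound. It holds trivially before the first release.

**Lemma 2.** *The release of a job preserves (1).*

*Proof:* For $\alpha\ge0$ put $X_k=\sum_{i>k}(x_i-\alpha)^+$ and $Y_\kappa=\int_\kappa^\infty(y-\alpha)^+$. Condition (1) is equivalent to
$$X_k\le Y_\kappa+\tau(k,\kappa)\quad\text{for all }k,\kappa,\alpha.\tag{2}$$
To obtain (2), subtract $\ell\alpha$ from both sides of (1) and maximize over $\ell$. For the converse, take $\alpha=y(\kappa+\ell)$ and add $\ell\alpha$ to both sides of (2).

Let job $j$ be released, let primes denote the new values, and put $\hat p=(p_j-\alpha)^+$. The new pieces occupy $[\rho_j,\rho_j+1)$. Let $\theta$ be the length of the part of this interval to the left of $\kappa$. By the definition of $Y$ and by (w1) and (w2),
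$$Y'_\kappa=Y_{\kappa-\theta}+(1-\theta)\hat p,\qquad w(\kappa)\ge(1+\beta\theta)\,w(\kappa-\theta).$$

If $k\ge1$, then $X'_k\le X_k+\hat p$ and $X'_k\le X_{k-1}$. Average these bounds with weights $1-\theta$ and $\theta$, and apply (2) at $\kappa-\theta$. This gives
$$X'_k\le Y'_\kappa+(1+\beta\theta)\,\tau(k,\kappa-\theta)\le Y'_\kappa+\tau(k,\kappa).$$

If $k=0$, then $X'_0=X_0+\hat p\le Y'_\kappa+\theta\hat p+\tau(0,\kappa-\theta)$. This suffices, because $\tau(0,\kappa)-\tau(0,\kappa-\theta)\ge\theta T\ge\theta\hat p$. ∎

**Lemma 3.** *Suppose (1) holds at the start of a slot in which the fractional schedule has load $W$. Then the jobs can be given rates in $[0,1]$, with sum at most $W$, so that (1) holds at the end of the slot.*

*Proof:* Let $y'$ describe the fractional schedule at the end of the slot. Sorting preserves pointwise inequalities, so $y-1\le y'\le y$. Hence $\Omega(\kappa)=\int_0^\kappa(y-y')$ is nondecreasing and 1-Lipschitz, with values in $[0,W]$. Define
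$$\Delta(k,\ell,\kappa)=\sum_{i=k+1}^{k+\ell}x_i-\int_\kappa^{\kappa+\ell}y'-\tau(k,\kappa).$$
This is the work that positions $k+1,\dots,k+\ell$ need. By (1),
$$\Delta(k,\ell,\kappa)\le\Omega(\kappa+\ell)-\Omega(\kappa)\le\ell.\tag{3}$$

Consider any finite sequence of triples $(k_i,\ell_i,\kappa_i)$, with values $\Delta_i$. For consecutive triples put $o_i=(k_i+\ell_i-k_{i+1})^+$. We claim that
$$\sum_i\Delta_i-\sum_io_i\le W.\tag{4}$$

If $\kappa_i+\ell_i\le\kappa_{i+1}+o_i$ for every $i$, then $\Omega(\kappa_i+\ell_i)-\Omega(\kappa_{i+1})\le o_i$, and (4) follows by summing (3). Otherwise choose $i$ with $\kappa_i+\ell_i>\kappa_{i+1}+o_i$. We shorten the sequence without decreasing the left side of (4), so the claim follows by induction.

*Case $\ell_{i+1}\le o_i$.* Delete triple $i+1$. This loses $\Delta_{i+1}\le\ell_{i+1}$ and decreases the sum of the $o$'s by at least $\ell_{i+1}$.

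*Case $\ell_{i+1}>o_i$.* Replace both triples by $(k_i,\ \ell_i+\ell_{i+1}-o_i,\ \kappa_i)$. It ends no later than $k_{i+1}+\ell_{i+1}$, so the next $o$ does not increase. Both $x$ and $y'$ are nonincreasing, $k_i+\ell_i\le k_{i+1}+o_i$, and $\kappa_i+\ell_i>\kappa_{i+1}+o_i$. The new triple therefore has value at least
$$\Delta_i+\sum_{s=k_{i+1}+o_i+1}^{k_{i+1}+\ell_{i+1}}x_s-\int_{\kappa_{i+1}+o_i}^{\kappa_{i+1}+\ell_{i+1}}y'
\;=\;\Delta_i+\Delta_{i+1}-\Delta(k_{i+1},o_i,\kappa_{i+1}).$$
By (3), this is at least $\Delta_i+\Delta_{i+1}-o_i$. This proves (4).

Now form a directed graph on $\{0,\dots,\nu\}$. It has an arc $k\to k+\ell$ of weight $\Delta(k,\ell,\kappa)$ for each triple, arcs $i-1\to i$ of weight $0$, and arcs $i\to i-1$ of weight $-1$. By (4), every walk has weight at most $W$. Let $V_i\in[0,W]$ be the supremum of the weights of walks ending at $i$. The numbers $v_i=V_i-V_{i-1}$ lie in $[0,1]$ and have sum at most $W$. The vector $\tilde x=x-v$ satisfies
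$$\sum_{i=k+1}^{k+\ell}\tilde x_i\le f(k,\ell):=\inf_\kappa\Big(\int_\kappa^{\kappa+\ell}y'+\tau(k,\kappa)\Big).\tag{5}$$
As a function of real $\ell\ge0$, $f(k,\ell)$ is nonnegative, nondecreasing and concave.

It remains to make $\tilde x$ sorted and nonnegative. Let $S$ be its sequence of partial sums, let $\hat S$ be the least concave majorant of $S$, and let $\hat x$ be the sequence of increments of $\hat S$. Then $\hat x$ is nonincreasing and has the same sum as $\tilde x$. If $s<i\le s'$, where $s,s'$ are consecutive integers at which $\hat S=S$, then
$$x_i-1\le\tilde x_{s+1}\le\hat x_i\le\tilde x_{s'}\le x_i .$$
So the rates $x_i-\hat x_i$ still lie in $[0,1]$.

The function $\ell\mapsto\hat S(k+\ell)-\hat S(k)$ is at most $f(k,\ell)$ at $\ell=0$ and wherever $\hat S(k+\ell)=S(k+\ell)$. It is linear between these points, so by concavity of $f$ the vector $\hat x$ satisfies (5). Finally, replace the negative entries of $\hat x$ by $0$. This only lowers rates. It preserves (5), since those entries form a suffix and $f$ is nondecreasing in $\ell$. ∎

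**Theorem 4.** *There is a plain schedule of the same jobs in $I$, with defect larger by $\eta$ and with no larger load in any slot, in which at most*
$$1+\frac{\ln w(A(t))+9\ln n}{\ln(1+\beta)}$$
*jobs are alive in each slot $t$. It can be computed in polynomial time if $\ln w$ is piecewise linear on $[0,n]$ with polynomially many given pieces.*

*Proof:* Apply Lemmas 2 and 3 in chronological order. For the computation, we evaluate $f$ from above with error at most $n^{-9}$. This amounts to minimizing a linear plus an exponential function on polynomially many intervals. We then solve the difference constraints for $V$, and round the new remaining times up to multiples of $n^{-9}$. Both lemmas remain valid if a nonnegative constant is added to $\tau$. Hence (1) holds throughout with an additional error of at most $T(n+1)n^{-9}\le\eta/2$.

Let $D_j$ be the first integer time at which job $j$ has remaining time at most $\eta$. Discard its later processing, and scale its rates to have sum $p_j-\eta$. At time $b$ we have $y=0$, and $\tau(0,0)=0$. Thus $D_j\le b$.

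After the releases at time $t$, apply (1) with $\kappa=A(t)$ and $k=\lceil(\ln w(\kappa)+9\ln n)/\ln(1+\beta)\rceil$. The integral vanishes, and $\tau(k,\kappa)\le Tn^{-9}/\beta\le\eta/2$. So at most $k$ jobs have remaining time greater than $\eta$. ∎

**Corollary 5.** *For any $\beta\in[1/n,1]$, the plain schedule can be chosen with at most $(1+\beta)A(t)+L/\beta$ jobs alive in each slot $t$.*

*Proof:* Take $w(\kappa)=e^{\beta\kappa}$ and use $\ln(1+\beta)\ge\beta/(1+\beta)$. ∎

**Thin pieces.** The additive loss is smaller for schedules that are nearly plain. In a *$\theta$-schedule*, each job has a *main* piece of width $1-\theta$ with deadline $D_j$, and a *thin* piece of width $\theta$ with deadline $D'_j\ge D_j$. The *span* of the job is $[r_j,D'_j)$, and its *score* is
$$(D_j-r_j)+L^{-5}(D'_j-D_j).$$
The score of a schedule is the sum over its jobs. It bounds the cost when $\theta\le L^{-5}$. Moving a fraction of each main piece into the thin piece increases $\theta$ without changing the score. In the same way, a plain schedule is a $\theta$-schedule whose score equals its cost.

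**Lemma 6.** *Let $B\ge4$ and $\theta\le1/(4L^{12}B)$. A $\theta$-schedule in $I$ of score $s$ can be converted in polynomial time to a plain schedule in $I$ of cost at most*
$$(1+4L^{-2})\,s+(3+L/\ln B)\,|I|.$$
*No load increases, and the defect increases by $2\eta$.*

*Proof:* Call a slot *crowded* if it lies in more than $L^{10}$ spans. The spans have total length at most $L^5s$, so at most $s/L^5$ slots are crowded. For each maximal run of crowded slots, apply Corollary 5 with $\beta=L^{-2}$ to the jobs whose spans lie inside the run. The resulting fractional schedule has cost at most $(1+2L^{-2})s$.

A span that meets a run without lying inside it contains an adjacent uncrowded slot. So each slot now lies in the spans of at most $2L^{10}$ jobs with two pieces. Every rank is therefore within $\gamma=1/(2L^2B)$ of an integer.

Let $\phi(\kappa)$ be the measure of the set of points of $[0,\kappa]$ within $\gamma$ of an integer. Put
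$$\beta=B-1,\qquad w(\kappa)=B^{\lceil\kappa-\gamma\rceil}e^{B\phi(\kappa)}.$$
Then $w(0)=1$ and (w1) holds. For (w2), let $|\rho_j-i|\le\gamma$ with $i$ an integer, and let $x\in[0,1]$. If $\rho_j+x>i+\gamma$, the first factor of $w$ grows by at least $B$ between $\rho_j$ and $\rho_j+x$. Otherwise the second factor grows by $e^{Bx}$.

Since $\phi(\kappa)\le2\gamma(\kappa+1)$, we have $\ln w(\kappa)\le(1+L^{-2})(\kappa+1)\ln B$. Theorem 4 thus leaves at most $(1+L^{-2})A(t)+3+L/\ln B$ jobs alive in slot $t$. Summing over $t$ proves the lemma. ∎

## 3 A Linear Program for Many Machines

Pieces of one job with equal deadlines can be merged. A cheapest fractional schedule is therefore given by the following program, where $r_j\le t<D\le T$:
$$\begin{aligned}
\text{minimize}\quad&\textstyle\sum_{j,D}(D-r_j)\,\mu_{jD}\\
\text{subject to}\quad&\textstyle\sum_D\mu_{jD}=1&&\text{for all }j,\\
&\textstyle\sum_tz_{jDt}=p_j\,\mu_{jD}&&\text{for all }j,D,\\
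&0\le z_{jDt}\le\mu_{jD}&&\text{for all }j,D,t,\\
&\textstyle\sum_{j,D}z_{jDt}\le m&&\text{for all }t.
\end{aligned}\tag{6}$$

**Theorem 7.** *For any $\beta\in[1/n,1]$, a schedule of total flow time at most $(1+\beta+L/(\beta m))\,\mathrm{OPT}$ can be computed in polynomial time. For $m\ge\log n$ this gives ratio $1+O(\sqrt{(\log n)/m})$.*

*Proof:* Let $Z\le\mathrm{OPT}$ be the value of (6). Apply Corollary 5 to an optimal solution, and then Lemma 1. We obtain a busy schedule with $N(t)\le(1+\beta)A(t)+L/\beta$ unfinished jobs in slot $t$. Its total flow time is $T+\sum_t(N(t)-m)^+$, and $N(t)>m$ in at most $T/m$ slots.

The fractional load of slot $t$ is at most $\min\{A(t),m\}$, so $\sum_t(A(t)-m)^+\le Z-T$. The total flow time is thus at most $T+(Z-T)+\beta Z+LT/(\beta m)$. For the last statement take $\beta=\min\{1,\sqrt{L/m}\}$. ∎

## 4 A Dynamic Program for $P|r_j,\mathrm{pmtn}|\sum F_j$

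**Parameters.** Fix a rational $\varepsilon\in[1/L,L]$. We aim for ratio $1+O(\varepsilon)$, and allow $\varepsilon>1$ so as to obtain polynomial time. Put
$$\bar\varepsilon=\min\{\varepsilon,1\},\qquad H=\frac L{\varepsilon\bar\varepsilon}.$$
If $m>H$, Theorem 7 with $\beta=\bar\varepsilon$ gives ratio $1+2\varepsilon$. So assume $m\le H$.

The program splits time recursively at points where few jobs are alive. When more jobs are alive it can afford a larger additive loss, so it works at a lower precision. Let $G=\lceil\log_2(L/\bar\varepsilon)\rceil=O(\log L)$. For each *grade* $g=0,\dots,G$ define
$$d_g=2^g/\varepsilon,\qquad B_g=4^{\lceil L/2^g\rceil},\qquad\delta_g=\frac1{L^{14}B_g}.$$
At grade $g$ we split at points with at most $d_g$ jobs and use precision $\delta_g$. We have $H\le d_G\le2H\le2L^3$. The number $1$ and all $\delta_g$ are multiples of $\delta_0$, and $\log(1/\delta_0)=O(L)$. All counting below rests on the estimate
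$$\prod_{g=0}^G(LB_g)^{O(d_g)}=\exp\big(O(H\log L+GL/\varepsilon)\big)=L^{O(H)}.\tag{7}$$

**Subproblems.** A *subproblem* consists of an interval $I=[a,b)$, a set of *named* jobs released in $I$, and a list of $q$ *requests*. Each request has a width and a window $[s,f)\subseteq I$. Requests stand for pieces whose deadlines were chosen higher in the recursion. The jobs released in $I$ and not named are the subproblem's *own* jobs. To represent idle time we add a request $0$ with width $m$ and window $I$.

A *realization* of $u=(u_0,\dots,u_q)$ consists of a fractional schedule of the own jobs within $I$, together with rates for the requests. Request $i$ runs inside its window, at rates between $0$ and its width, and receives $u_i$ in total. The total rate in each slot is at most $m$. We consider only vectors with $\sum_iu_i=m|I|-\sum_{j\text{ own}}p_j$. Thus a realization without defect fills every slot exactly.

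Let $\Psi(u)$ be the minimum cost of the own jobs in a realization of $u$ without defect, or $\infty$ if there is none. This function is convex and is given by a linear program like (6).

**Boxes.** Write $u(S)=\sum_{i\in S}u_i$. Choose an ordering of $\{0,\dots,q\}$, and let $S_1\subset\dots\subset S_q$ be its proper nonempty prefixes. A *box* is the set of vectors obtained by restricting each $u(S_k)$ to a bounded closed interval. A box is *$(c,\delta)$-safe* if
$$\Psi\big(u'+(u''-u')/\delta\big)\le2c\qquad\text{for all }u',u''\text{ in the box}.$$
In a safe box, a realization of $u'$ becomes a realization of $u''$ when we mix in a fraction $\delta$ of an inexpensive schedule. Safe boxes play a role similar to Macbeath regions in convex geometry [11]. The flow structure of our problem keeps their number small.

**Lemma 8.** *Given a subproblem, $c\ge1$ and $\delta\in(0,1)$, one can compute $((q+1)L/\delta)^{O(q)}$ boxes that are $(c,\delta)$-safe and cover all $u\in\delta_0\mathbb Z^{q+1}$ with $\Psi(u)\le c$. The time is polynomial in this bound and in $n$.*

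*Proof:* We may assume that $q\ge1$ and that some vector has $\Psi\le c$. For each $S$ compute $\gamma(S)=\max\{u(S):\Psi(u)\le c\}$. Put $\zeta=\delta/(2(q+1)^4)$. For $S$ we use the intervals
$$[\,\gamma(S)-\delta_0(1+\zeta)^{i+1},\ \gamma(S)-\delta_0(1+\zeta)^i\,],\qquad i=0,1,\dots,O(L/\zeta),$$
and the single point $\delta_0\lfloor\gamma(S)/\delta_0\rfloor$. Each multiple $x\in[0,\gamma(S)]$ of $\delta_0$ lies in one of these, of length at most $\zeta(\gamma(S)-x)$.

Form all boxes from these intervals, over all orderings, and keep the safe ones. By convexity, safety can be tested on pairs of vertices. Fix $u$ as in the statement. We show that it lies in a safe box.

Let $K=\{v:\Psi(v)\le2c\}$ and let $\mathbf e_i$ denote the unit vectors. For $i\ne j$, let $t_{ij}$ be the largest $t$ with $u+t(\mathbf e_i-\mathbf e_j)\in K$. We first prove
$$\gamma(S)-u(S)\le\sum_{i\in S,\ j\notin S}t_{ij}.\tag{8}$$

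Let $v$ attain $\gamma(S)$, and take cheapest realizations of $u$ and $v$. Subdivide pieces so that each job has the same list of widths in both. Give each piece the later of its two deadlines. The resulting pieces have cost at most $2c$.

Both realizations are now flows in one bipartite network, from pieces and requests to slots. They have equal totals at every piece and every slot. Their difference decomposes into cycles and paths that agree with it in sign on every arc. Each path goes from a request $i$ with $v_i>u_i$ to a request $j$ with $v_j<u_j$. Adding just the paths from $i$ to $j$ to the first flow keeps it feasible, so these paths carry at most $t_{ij}$. The paths leaving $S$ carry at least $v(S)-u(S)$. This proves (8).

Next we choose the ordering, recursively, starting with $Q=\{0,\dots,q\}$. For $|Q|\ge2$ put
$$t(Q)=\min_{\emptyset\ne R\subsetneq Q}\ \max_{i\in R,\ j\in Q\setminus R}t_{ij}.$$
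Place a minimizing $R$ before $Q\setminus R$, and order both parts recursively. By the definition of $t(Q)$, the arcs $i\to j$ with $t_{ij}\ge t(Q)$ make $Q$ strongly connected.

Let $i_k$ be the last element of $S_k$ and $j_k$ the next element of the ordering. Let $t_k$ be the largest $t(Q)$ among the sets $Q$ of the recursion that contain both. Any $i\in S_k$ and $j\notin S_k$ were separated in such a set, so $t_{ij}\le t_k$. By (8),
$$\gamma(S_k)-u(S_k)\le(q+1)^2t_k.$$

There are paths from $i_k$ to $j_k$ and back, each with at most $q$ arcs, on which $t_{ij}\ge t_k$. Averaging along them gives $u\pm(t_k/q)(\mathbf e_{i_k}-\mathbf e_{j_k})\in K$. Any vector $v$ with sum zero equals $\sum_kv(S_k)(\mathbf e_{i_k}-\mathbf e_{j_k})$. Averaging over $k$ shows that $u+v\in K$ whenever $|v(S_k)|\le t_k/q^2$ for all $k$.

Take the box for this ordering that contains $u$, with intervals of length at most $\zeta(\gamma(S_k)-u(S_k))$. For $u',u''$ in it, the vector $v=u'-u+(u''-u')/\delta$ satisfies
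$$|v(S_k)|\le(2\zeta/\delta)(q+1)^2t_k\le t_k/q^2.$$
So this box is safe. ∎

**Admissible subproblems.** The *$g$-classes* group the jobs by the value of $\lfloor\log_{1+\delta_g}p_j\rfloor$. A job is *$g$-recent at $t$* if it is among the last $20m+\lceil2d_g\rceil$ jobs of its $g$-class released before $t$. There are $L^{O(1)}B_g$ such jobs. A job that is $g$-recent at $t$ is also $g$-recent at every $t'\in(r_j,t]$.

Let $\mathcal D(s)$ be the set of integers $f\in(s,T]$ divisible by some $2^i$, $i\ge0$, with $f-s\le3L\,2^i$. It has $O(L^2)$ elements. If $f\in\mathcal D(s)$ and $s\le s'<f$, then $f\in\mathcal D(s')$.

Rounding a deadline $D\in(s,b]$ up to $\mathcal D(s)\cup\{b\}$ increases it by at most $(D-s)/L$. Indeed, $D\in\mathcal D(s)$ if $D-s<L$. Otherwise use the next multiple of the largest power of two not exceeding $(D-s)/L$, or $b$ if that comes first.

A subproblem is *admissible at grade $g$* if it satisfies both of the following:

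- **(a1)** Its named set is $J_0\cup\dots\cup J_g$, where $J_i$ consists of at most $2d_i$ jobs that are $i$-recent at $b$.
- **(a2)** It has $q\le8d_g$ requests. Each has width $2\delta_i$ or $1-2\delta_i$ for some $i\le g$. Its window $[s,f)$ starts at $a$ or at the release time of a named job, and $f\in\mathcal D(s)\cup\{b\}$.

For each such subproblem we compute the boxes of Lemma 8 with $\delta=\delta_g$, for every power of two $c\in[1,2nT]$. Each box is labelled with its $c$. By (7), there are $n^{O(1)}L^{O(H)}$ subproblems and boxes in all.

**The recurrence.** We compute a value $F(\sigma,g,h,X)$ for each subproblem $\sigma$ admissible at grade $g$, each of its boxes $X$, and each level $h=1,\dots,L$. A vector $u$ is *offered at price $v$* for $(\sigma,g,h)$ if one of the following rules applies. The last two require $h\ge2$.

1. *Leaf.* Either $|I|=1$ and $v=\Psi(u)$, or $v=(1+\bar\varepsilon)\Psi(u)+L|I|/\bar\varepsilon$.

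2. *Promotion.* We have $g<G$, the vector $u$ lies in a box $X'$ of $\sigma$ at grade $g+1$, and
$$v=(1+4L^{-2})\,F(\sigma,g+1,h-1,X')+2^{g+3}|I|.$$

3. *Split.* Choose an integer $e\in(a,b)$ and at most $2d_g$ own jobs that are $g$-recent at $e$. Name these jobs. For each, choose deadlines $D_j\le D'_j\le b$ in $\mathcal D(r_j)\cup\{b\}$. Create a request on $[r_j,D_j)$ of width $1-2\delta_g$ and a request on $[r_j,D'_j)$ of width $2\delta_g$.

   Restrict the named set and all requests to $[a,e)$ and to $[e,b)$, dropping requests with empty windows. The resulting subproblems $\sigma_1,\sigma_2$ must be admissible at grade $g$. Choose a vector in a box $X_1$ of $\sigma_1$ and a vector in a box $X_2$ of $\sigma_2$. The two parts of each old request $i$ must add up to $u_i$. The two parts of each new request of job $j$ must add up to its width times $p_j$. The price is
$$F(\sigma_1,g,h-1,X_1)+F(\sigma_2,g,h-1,X_2)$$
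   plus the scores of the newly named jobs.

For a box $X$ with label $c$, define
$$F(\sigma,g,h,X)=\frac{4c+L|I|}{L^5}+\min\{v:\text{some }u\in X\text{ is offered at price }v\}.\tag{9}$$
Once the discrete choices are fixed, each rule is a linear program. By (7), the whole table is computed in time $n^{O(1)}L^{O(H)}$.

The *root* subproblem has interval $[0,T)$, no named jobs, and $q=0$. Let $F^*$ be its least value at grade $0$ and level $L$.

**Lemma 9.** *A schedule of total flow time at most $F^*$ can be constructed from the table in polynomial time.*

*Proof:* We show by induction on $h$ that, if $F(\sigma,g,h,X)$ is finite, every $u\in X$ has a realization by an $(h+2)\delta_g$-schedule with defect $2h\eta$ and score at most $F(\sigma,g,h,X)$.

Let $u'\in X$ and $v$ attain the minimum in (9). We first realize $u'$ by an $(h+1)\delta_g$-schedule of score at most $v$.

- For a leaf with $|I|=1$, all own jobs have deadline $b$, so their schedule can be taken plain. For any other leaf, apply Corollary 5 with $\beta=\bar\varepsilon$.
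- For a promotion, apply Lemma 6 with $B=B_{g+1}$ to the realization given by induction. This is valid because $(L+2)\delta_{g+1}\le1/(4L^{12}B_{g+1})$ and $3+L/\ln B_{g+1}\le2^{g+3}$.
- For a split, concatenate the two realizations given by induction. The new requests become the pieces of the newly named jobs.

Rounding never increases the load of the own jobs in any slot, so the requests keep their rates.

Let $z=u'+(u-u')/\delta_g$. Since $X$ is safe, $\Psi(z)\le2c$. Corollary 5 with $\beta=1$ gives a plain realization of $z$ of cost at most $4c+L|I|$. Combine the realizations of $u'$ and $z$ with weights $1-\delta_g$ and $\delta_g$, after raising both defects to $2h\eta$. The result realizes $u$.

Each old main piece now has width at least $1-(h+2)\delta_g$. Keep that much of it as the main piece. Merge the rest of the job into one thin piece with the latest of the deadlines involved. The score increases by at most $(4c+L|I|)/L^5$, which completes the induction.

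At the root, discard the thin pieces. The missing work is at most $(L+2)\delta_0T+2L\eta n<1$. By Lemma 1, the main deadlines can all be met. The recursion has depth at most $L$ and at most $T$ nodes at each depth, so it takes polynomial time. ∎

## 5 The Approximation Ratio

It remains to bound $F^*$. We transform an optimal schedule into one that the recurrence can follow.

**Exchanges.** For equal processing times, the reductions of [4] put jobs in order of release. The next lemma is a substitute for nearly equal processing times. A thin piece of a third job absorbs the difference in length.

**Lemma 10.** *In a fractional schedule, let job $i$ have one piece, with $r_i<e<D_i$. Let $C$ be a set of at least $20m$ jobs of its $g$-class, each with one piece, with release time at least $r_i$ and deadline at most $e$. Then we can choose distinct $j,k\in C$ and reschedule $i,j,k$, without changing any load, so that:*

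- *jobs $i$ and $j$ have one piece each, and their deadlines are interchanged;*
- *job $k$ has a main piece with its old deadline, and a thin piece of width $2\delta_g$ with the old deadline of $i$.*

*Proof:* Write $\delta=\delta_g$ and $p=p_i$. Let $z_j$ be the rate vector of job $j$, and let $\langle\cdot,\cdot\rangle$ be the inner product over slots. Processing times in $C$ lie within $\delta p$ of $p$.

Loads are at most $m$, so some $j_1\in C$ has $\langle z_i,z_{j_1}\rangle\le p/20$. Likewise, another $j_2\in C$ has $\langle z_i+z_{j_1},z_{j_2}\rangle\le3p/19$. Call these two jobs $j$ and $k$, in such a way that $D_k\le D_j$. The three pairwise products of $z_i,z_j,z_k$ have sum at most $p/4$.

Let $v$ be the work done on $i$ from time $D_j$ on. If $v=0$, no rates need to change. Otherwise, first transfer work from $j$ to $i$, at rate at most $z_j(t)(1-z_i(t))$ in slot $t$, up to a total of $v$. The available amount is $p_j-\langle z_i,z_j\rangle$, which is at least $p/2$. It is also at least $v-\delta p$, because $\langle z_i,z_j\rangle\le p-v$. The amount $v'$ still missing therefore satisfies $v'\le\delta p$ and $v'\le2\delta v$.

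Let $z'_i\le z_i+z_j$ be the new rates of $i$. Transfer $v'$ from $k$ to $i$, at rate at most $2\delta z_k(t)(1-z'_i(t))$. This is possible, since the available amount is at least $2\delta(p_k-p/4)\ge\delta p$.

Job $i$ now receives $p$ before time $D_j$. Give its later rates to $j$ and $k$ in the proportion $(v-v'):v'$. This restores their totals, and $k$ has rate at most $2\delta$ in those slots. The main piece of $k$ is $(1-2\delta)z_k$, and the rest of its rates form the thin piece. ∎

**The decomposition.** Start with a plain schedule of cost $\mathrm{OPT}$, and write $F_i=D_i-r_i$ for its flow times. We build a tree of intervals from the top down, changing the schedule as we go. Let $N(t)$ be the current number of spans containing slot $t$. A span $[r,D')$ *crosses* $e$ if $r<e<D'$. When a node with interval $I$ is reached, each unnamed job released in $I$ will have one piece, with its span inside $I$. These are the node's own jobs.

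Suppose a node $[a,b)$ of grade $g$ contains an interior point $e$ with $N(e)\le d_g$. We *split at $e$* as follows.

While an own job $i$ crosses $e$ and is not $g$-recent at $e$, apply Lemma 10. For $C$ take the jobs of its class that are $g$-recent at $e$ and whose spans end by $e$. We say that $i$ is *shortened*. Each exchange replaces one crossing job that is not recent by two that are recent. So at most $2d_g$ spans ever cross $e$, and $|C|\ge20m$. The jobs of $C$ are released in $[r_i,e)$. They are own jobs, because every named job released in the node crosses $b$.

Then name all own jobs that cross $e$. Divide each one that has a single piece into pieces of widths $1-2\delta_g$ and $2\delta_g$ with equal deadlines. Round both deadlines of each newly named job $j$ up to $\mathcal D(r_j)\cup\{b\}$. The children $[a,e)$ and $[e,b)$ have grade $g$. Named jobs are never changed again, and $N(t)$ never decreases.

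The root is $[0,T)$, with grade $0$. For a node $I=[a,b)$ of grade $g$, let $M$ be the set of integers in $[a+|I|/3,\ b-|I|/3]$. If $|I|\ge2$, then $|M|\ge|I|/4$. Use the first of the following cases that applies.

1. If $|I|=1$, the node is a leaf.
2. If some $e\in M$ has $N(e)\le d_g$, split at $e$.
3. If $g<G$, promote the node: give it one child, with the same interval and grade $g+1$.
4. Otherwise, split at the last $a'\in(a,\min M)$ with $N(a')\le d_G$. If there is none, put $a'=a$. Then split $[a',b)$ at the first $b'\in(\max M,b)$ with $N(b')\le d_G$. If there is none, put $b'=b$. Declare $[a',b')$ a *heavy leaf*, and continue with the outer parts.

In a heavy leaf, $N(t)>H$ in every slot except possibly the first, and hence in at least half of its slots.

Each node defines a subproblem. Its named jobs are those released in its interval and named above it. Its requests are the pieces of all jobs named above it, restricted to its interval.

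**Lemma 11.** *The tree has at most $L$ levels, and each node's subproblem is admissible at the node's grade. In the final schedule, $\sum_tN(t)\le24\,\mathrm{OPT}$, and the total score is at most $(1+2/L)\,\mathrm{OPT}$.*

*Proof:* Case 2 multiplies lengths by at most $2/3$. Case 4 uses at most two splits and leaves outer parts of length at most $|I|/3$. So there are at most $\log_{3/2}T+G+3\le L$ levels.

Fix a node $I=[a,b)$ of grade $g$. Let $J_i$ be the set of its named jobs that were named at grade $i$. Each was named at a split point $e\ge b$, so it is $i$-recent at $b$. All of them cross the leftmost of these split points, so $|J_i|\le2d_i$. This gives (a1).

Every job that contributes a request crosses $a$ or $b$. Each of these points is $0$, $T$, or a split point of grade at most $g$. After a split, no new span comes to cross the split point. Hence at most $4d_g$ jobs contribute requests, two each. Their windows have the required form by the monotonicity of $\mathcal D$. This gives (a2).

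An exchange preserves the sum of the main deadlines. It increases the total span length by at most the current span length of the shortened job $i$. This length is at most $F_i$, and it is at most the length of the node.

Suppose $i$ is first shortened at $e_1$, so that $e_1-r_i\le F_i$. Any later node $I$ in which $i$ is shortened ends by $e_1$ and is split after $r_i$. Its right part therefore has length at most $F_i$. Except at the second split of case 4, the right part has length at least $|I|/3$. Then $|I|\le3F_i$, and $i$ passes to a node of length at most $2|I|/3$. These nodes contribute at most $9F_i$ in total. The exceptional split puts $i$ in a leaf, so it occurs at most once.

Shortening job $i$ thus adds at most $11F_i$ to the spans. Apart from the rounding of deadlines, the spans have total length at most $12\,\mathrm{OPT}$, and the main windows have total length $\mathrm{OPT}$. Each job is rounded at most once, which lengthens its windows by a factor of at most $1+1/L$. Both bounds follow. ∎

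**Lemma 12.** $F^*\le(1+O(\varepsilon))\,\mathrm{OPT}$.

*Proof:* All widths in the final schedule are multiples of $\delta_0$. By flow integrality, we can keep its pieces and deadlines and make all rates multiples of $\delta_0$. These rates define a vector $u\in\delta_0\mathbb Z^{q+1}$ at every node, and the vectors satisfy the equations of the split rule.

If the own jobs of a node have final score $s$, then $\Psi(u)\le s$. Choose a power of two $c$ with $\max\{s,1\}\le c\le2s+1$, and a box with label $c$ that contains $u$. Give the root level $L$, and each child a level one lower than its parent. By Lemma 11, the tree describes a valid sequence of choices in (9).

Let $S$ be the final total score. Each job is paid for once, either when it is named or in a leaf. Leaving aside the factors $1+4L^{-2}$, the value of the tree is at most $(1+\bar\varepsilon)S$ plus the following three amounts.

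*Heavy leaves.* Their total length is at most $2\sum_tN(t)/H$. They contribute $L/\bar\varepsilon=\varepsilon H$ per slot, so at most $2\varepsilon\sum_tN(t)$ in all.

*Promotions.* The nodes promoted from grade $g$ are disjoint, and $N(t)>d_g$ in at least a quarter of their slots. All promotions together contribute at most
$$\sum_g2^{g+5}\,\big|\{t:\varepsilon N(t)>2^g\}\big|\le64\,\varepsilon\sum_tN(t).$$

*Boxes.* Nodes at one level have disjoint intervals and disjoint sets of own jobs. The first terms in (9) therefore sum to at most $L\,(8S+(L+4)T)/L^5$.

By Lemma 11, and since $T\le\mathrm{OPT}$ and $\varepsilon\ge1/L$, the total is $(1+O(\varepsilon))\mathrm{OPT}$. The omitted factors multiply it by at most $(1+4L^{-2})^G=1+O(1/L)$. ∎

**Theorem 13.** *The problem $P|r_j,\mathrm{pmtn}|\sum F_j$, with $m$ part of the input, has*

*(a) a deterministic polynomial-time $O(\log\log n)$-approximation algorithm, and*

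*(b) for each fixed $\varepsilon\in(0,1]$, a deterministic $(1+\varepsilon)$-approximation algorithm with running time $n^{O(\varepsilon^{-2}\log\log n)}$ times a polynomial in the input length.*

*Proof:* Theorem 7 and Lemmas 9 and 12 give ratio $1+O(\varepsilon)$ in time
$$n^{O(1)}\exp\Big(O\Big(\frac{L\log L}{\varepsilon\bar\varepsilon}\Big)\Big).$$
The scaling in Section 2 costs a further factor $1+O(1/n)$. For (a), take $\varepsilon=\lceil\ln L\rceil$. For (b), divide $\varepsilon$ by a suitable constant. The condition $\varepsilon\ge1/L$ then fails only for bounded $n$, where we solve the problem exactly. ∎

## 6 Final Remarks

It remains open whether $P|r_j,\mathrm{pmtn}|\sum F_j$ has a polynomial-time approximation scheme, or even a constant ratio for every $m$. By Theorem 7, it suffices to treat $m=O(\varepsilon^{-2}\log n)$ for the first question and $m\le\log n$ for the second.

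Our table spends $\Theta(\log\log n)$ bits on each job that crosses a split point, even at the lowest precision. It also records named jobs at $O(\log\log n)$ different precisions. A polynomial-time scheme along these lines would have to avoid both costs.

Theorem 4 does not refer to an objective function. It controls the load and the number of unfinished jobs in every slot, so it may also be useful when machine availability or waiting costs vary over time. We do not know whether it extends to machines of different speeds.
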